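\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lf}{\mathcal L}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\st}{\mathfrak{st}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ht}{\widetilde H}
\newcommand{\bM}{\mathbf M}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Real}{Re}

\title[The completed standard $\Lf$-function of $G_2$]{The Completed Standard $\Lf$-function of Cuspidal Representations of $G_2$ and Functoriality at All Places}
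\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be any cuspidal representation of the split group of type $G_2$ over a number field. We prove that its standard $\Lf$-function, twisted by a Hecke character and completed by the Langlands factors at all places, satisfies the functional equation, has finitely many poles and is bounded in vertical strips. The main step is that $\pi$ lifts to $GL_8$ along $\one\oplus\st$, compatibly with the local Langlands correspondence at every place. We also obtain the functional equation for $G_2\times GL_r$ and an exact criterion for $\pi$ to lift to $GL_7$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Euler products attached by Langlands to automorphic forms should behave like the Riemann zeta function. Once a factor is supplied at every place, they should satisfy a functional equation and have finitely many poles. An integral representation often continues the product over the unramified places, but it seldom identifies the other factors or controls the left half-plane.

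Let $G$ be the split group of type $G_2$ over a number field $F$, and let $\st$ be the seven-dimensional representation of $\widehat G=G_2(\C)$. Let $\pi=\otimes_v\pi_v$ be an irreducible cuspidal representation of $G(\A)$. Each $\pi_v$ has an $L$-parameter $\phi_v$, defined by Langlands for archimedean $v$ and by Gan and Savin \cite{GS1} for finite $v$. For a unitary cuspidal representation $\tau$ of $GL_r(\A)$ put
\[
\Lf(s,\pi\times\tau)=\prod_{\text{all }v}\Lf\bigl(s,(\st\circ\phi_v)\otimes\phi_{\tau_v}\bigr),
\]
and define $\varepsilon(s,\pi\times\tau)$ in the same way. When $\tau$ is a Hecke character $\chi$ we write $\Lf(s,\pi,\chi,\st)$. A superscript $S$ removes the factors at a finite set of places $S$.

Segal \cite{Seg1} proved, by means of a family of Rankin--Selberg integrals, that $\Lf^S(s,\pi,\chi,\st)$ is meromorphic. Our goal is the rest of Langlands' analytic conjecture for this function, with no hypothesis on $F$, $\pi$ or $\chi$.

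\begin{ThmA}
For all $\pi$ and $\tau$, the function $\Lf(s,\pi\times\tau)$ is meromorphic on $\C$ and
\[
\Lf(s,\pi\times\tau)=\varepsilon(s,\pi\times\tau)\,\Lf(1-s,\pi\times\tau^\vee).
\]
For every unitary Hecke character $\chi$, the function $\Lf(s,\pi,\chi,\st)$ has finitely many poles, all in $-1\le\Real s\le2$, and away from them it is bounded in vertical strips. It is entire for all $\chi$ outside finitely many classes modulo $|\cdot|^{i\R}$.
\end{ThmA}

We deduce this from a case of functoriality in its strong form.

\begin{ThmB}
The representation of $GL_8(\A)$ whose component at every place $v$ has parameter $\one\oplus\st\circ\phi_v$ is automorphic.
\end{ThmB}

Theorems \ref{thm:main} and \ref{thm:lift} are more precise. They locate the poles, and they list the non-generic Arthur parameters that can occur.

We compare the stable trace formula of $G$ with the trace formula of $PGSO_8$ twisted by triality. Two difficulties arise. First, $SL_3$ is also a twisted endoscopic group, and the adjoint representation of its dual group has the same weights as $\one\oplus\st$. Hecke operators therefore do not separate it from $G$. We project onto the stable part at the places in $S$ and then use positivity. Second, Hecke eigenvalues say nothing about the ramified places. We carry a filtration of the local characters, ordered by monodromy, through the whole comparison.

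As an application we show that $\pi$ lifts to $GL_7$, compatibly with all places, unless its parameter is generic and $\Lf(1,\pi,\one,\st)=0$ (Theorem \ref{thm:GL7}). This exception should never occur, but we have \emph{not} been able to exclude it. Theorems A and B hold in the exceptional case too. There the finiteness of the set of poles rests on the integrals of \cite{Seg1}.

Other integrals for the partial $\Lf$-function are due to Ginzburg \cite{Gin} for generic $\pi$, to Gurevich and Segal \cite{GuS}, and to Ginzburg and Hundley \cite{GH}. The poles in $\Real s>\frac12$ are studied in \cite{Seg2}. The functional equation was proved in \cite{CDD} for quaternionic modular forms of level one and even weight over $\mathbb Q$ with a non-zero $\Z^3$-coefficient. Gan and Savin \cite{GS2} proved it under hypotheses that include a non-zero cuspidal theta lift to $PGSp_6$.

The twisted trace formula for triality was used by Gan \cite{Gan2} for the adjoint lifting from $GL_3$. Du, Peng and Wang \cite{DPW} use it to attach parameters of $PGSO_8$ to the unramified Hecke eigenvalues of $G$. Our comparison has the same outline as in these two papers, and the positivity argument follows the method of \cite[\S3.5]{Art}. Takanashi \cite{Tak} proved the local character identities on which we rely, as well as multiplicity formulas for parameters coming from $PGL_3$ and $SO_4$. A classification for $G_2$ by Gan, Shin and Takanashi is announced in \cite{Gan2}. Our contribution is the compatibility at every place for every cuspidal $\pi$, and its analytic consequences. We use \cite{Art}, \cite{MW} and \cite{Tak} in the unconditional form provided by the preprints \cite{AGIKMS} and \cite{HD}.

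\section{Preliminaries}

\subsection{Two Orders on Local Parameters}
Fix a place $v$. A \emph{parameter} $\Phi$ is a semisimple $N$-dimensional representation of $W_{F_v}\times SL_2(\C)$ if $v$ is finite, and of $W_{F_v}$ otherwise. Let $S_d$ be the $d$-dimensional irreducible representation of $SL_2(\C)$. Let $M(\Phi)$ be the standard module of $GL_N(F_v)$ attached to $\Phi$, and $J(\Phi)$ its Langlands quotient. Write
\[
\Phi\le\Phi'\quad\text{if $J(\Phi')$ is a constituent of $M(\Phi)$.}
\]
We use three known properties of this relation.
\begin{itemize}
\item[(O1)] $\Phi\le\Phi'$ if and only if, in the geometric parameter space, the orbit of $\Phi$ lies in the closure of the orbit of $\Phi'$. See \cite{Zel} for finite $v$. For archimedean $v$ this follows from the multiplicity formula of \cite[Ch.~1]{ABV}, since for $GL_N$ the stabilizers are connected and the stalks of the intersection complexes lie in degrees of one parity. Hence $\le$ is a partial order. It is preserved by direct sums, by tensoring with a fixed parameter, and by composing with an algebraic representation of $GL_N(\C)$.
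\item[(O2)] If $\Phi\oplus\Psi\le\Phi'\oplus\Psi$, then $\Phi\le\Phi'$. Indeed, the orbits are isomorphism classes of representations of Dynkin quivers, of type $D$ if $F_v=\R$ and of type $A$ otherwise. Their closure order is given by inequalities between dimensions of $\mathrm{Hom}$ spaces \cite{Bon}.
\item[(O3)] If $\Phi\le\Phi'$, then $\Phi$ and $\Phi'$ have the same $\gamma$-factor, and $\Lf(s,\Phi')/\Lf(s,\Phi)$ is entire \cite{Jac}.
\end{itemize}

For finite $v$ we need a second order. Let $\lambda(\Phi)$ be the pull-back of $\Phi$ along $w\mapsto(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$. Write $\Phi=\bigoplus\Phi_i|\cdot|^{x_i}$ with $\Phi_i$ irreducible and bounded on $W_{F_v}$ and $x_i\in\R$, and put $e(\Phi)=\sum x_i^2\dim\Phi_i$. Define
\[
\Phi\preceq\Phi'\quad\text{if $\Phi=\Phi'$, or if $\lambda(\Phi)=\lambda(\Phi')$ and $e(\Phi')<e(\Phi)$.}
\]
For archimedean $v$, let $\preceq$ mean $\le$. The order $\preceq$ is preserved by direct sums.

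\subsection{The Groups}
Let $H$ be the split group $PGSO_8$, let $\theta$ be a pinned automorphism of order three, and put $\Ht=H\rtimes\theta$. Let $\rho:\widehat H=Spin_8(\C)\to SO_8(\C)\subset GL_8(\C)$ be dual to the isogeny $SO_8\to H$. Then $\widehat G=\widehat H^\theta$ and $\rho|_{\widehat G}=\one\oplus\st$.

The proper elliptic endoscopic groups of $G$ are $PGL_3$ and $SO_4$. The elliptic endoscopic groups of $\Ht$ are $G$, $SO_4$ and $SL_3$ \cite[\S3]{Gan2}. All are split, and their dual groups lie in $\widehat H$. The restriction of $\rho$ is $\one\oplus\one\oplus\mathrm{std}\oplus\mathrm{std}^\vee$ for $PGL_3$, and it is $\Ad$ for $SL_3$. For $SO_4$, in both of its roles, it is the sum of $\one$, the standard representation and one of the two three-dimensional representations.

Let $X$ be one of these groups, or $H$, or $SO_8$, or a Levi subgroup of one of them. An irreducible representation $\sigma$ of $X(F_v)$ has an eight-dimensional parameter $\Phi(\sigma)$, the composite of its $L$-parameter with $\rho$. For finite $v$ we use \cite{GS1} for $G$, \cite{Art} for $SO_{2m}$, and the correspondence for general linear groups in type $A$. For $H$ we take the parameter of any constituent of the pull-back to $SO_8$; the choice does not matter \cite{Xu1}.

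These assignments are compatible with the Langlands classification and with induction of tempered representations. Moreover, $\lambda(\Phi(\sigma))$ depends only on the cuspidal support of $\sigma$. For $G$ this follows from \cite[Theorem 2.4]{GS2}, and for $SO_{2m}$ see \cite{Xu2}.

\subsection{Virtual Characters}
Let $D(X)$ be the complex span of the irreducible characters of $X(F_v)$. Let $D(\Ht)$ be the span of the twisted characters of the $\theta$-stable irreducible representations of $H(F_v)$. In both cases the standard characters form a basis. Thus $D(X)=\bigoplus_\Phi D^\Phi(X)$, where $D^\Phi(X)$ is spanned by the standard characters with parameter $\Phi$. For a set $U$ of parameters put $D_U(X)=\bigoplus_{\Phi\in U}D^\Phi(X)$.

\begin{Lem}\label{lem:tri}
Suppose that $U$ is closed upwards for $\preceq$. Then $D_U(X)$ is the span of the irreducible characters whose parameter lies in $U$. The same holds for $\Ht$. For a Levi subgroup $M$ of $X$, parabolic induction maps $D_U(M)$ into $D_U(X)$.
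\end{Lem}

\begin{proof}
Let $\sigma'\neq\sigma$ be a constituent of the standard module with Langlands quotient $\sigma$. We claim that $\Phi(\sigma)\preceq\Phi(\sigma')$.

Let $v$ be finite. The two representations have the same cuspidal support, hence the same $\lambda$. The Langlands exponent of $\sigma'$ is strictly smaller than that of $\sigma$ in the dominance order \cite[XI.2.13]{BW}. Since $e\circ\Phi$ is the squared length of this exponent for a Weyl-invariant Euclidean norm, it decreases strictly.

Let $v$ be archimedean. The orbit of $\sigma$ lies in the closure of the orbit of $\sigma'$, and $\rho$ induces a morphism of geometric parameter spaces \cite[Ch.~1 and 6]{ABV}. The claim follows from (O1).

So the matrix relating standard and irreducible characters is unitriangular with finite blocks, and it respects $\preceq$. The same is true in the twisted case, because the standard module of a $\theta$-stable representation is $\theta$-stable. Finally, the character induced from a standard character is a sum of standard characters with the same parameter.
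\end{proof}

The proof applies equally to $GL_N$ and $SO_{2m}$ with their standard representations. In particular, $\Phi\le\Phi'$ implies $\Phi\preceq\Phi'$.

\subsection{Global Parameters}
A \emph{global parameter} is a formal sum $\psi=\boxplus_i\tau_i[d_i]$, where $\tau_i$ is a unitary cuspidal representation of $GL_{n_i}(\A)$ and $\sum n_id_i=8$. We write $\tau$ for $\tau[1]$. Let $\Pi_\psi$ be the isobaric sum of the representations $\tau_i|\det|^j$, for $j=\frac{d_i-1}2,\frac{d_i-3}2,\dots,\frac{1-d_i}2$. Let $\Phi_{\psi,v}$ be the parameter of $\Pi_{\psi,v}$, and let $c_v(\psi)$ be its Satake class.

We call $\psi$ \emph{generic} if all $d_i=1$. We call it \emph{orthogonal} if $\psi=\psi_0\boxplus\psi_1\boxplus\psi_1^\vee$, where in each summand $\tau[d]$ of $\psi_0$ the representation $\tau$ is of orthogonal type for odd $d$ and of symplectic type for even $d$.

By Jacquet and Shalika \cite{JS}, $\psi$ is determined by almost all of the $c_v(\psi)$. Also, the local components of $\tau_i$ are generic with exponents in $(-\frac12,\frac12)$, and $\Lf^S(s,\tau_i)$ has no zero in $\Real s\ge1$.

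\subsection{The Rankin--Selberg Integral}
For an \'etale cubic algebra $E$, let $H_E\supset G$ be the corresponding quasi-split form of $Spin_8$. Let $\E_E(\chi,f,s,g)$ be the Eisenstein series on $H_E$ attached to the character $\chi\,|\cdot|^{s+5/2}$ of the Heisenberg parabolic subgroup. Its unitary axis is $\Real s=0$. Put
\[
j_E(\chi,s)=\Lf(s+\tfrac52,\chi)\,\frac{\Lf_E(s+\frac32,\chi\circ N_{E/F})}{\Lf(s+\frac32,\chi)}\,\Lf(2s+1,\chi^2).
\]

\begin{Thm}[{\cite[Theorem 3.1]{Seg1}, with \cite[Theorem 3.1]{Gan1}}]\label{thm:segal}
For every cuspidal $\pi$ there is an $E$ such that, for $S$ large and factorizable data $\varphi\in\pi$ and $f$ unramified outside $S$,
\[
j_E(\chi,s)\int_{G(F)\backslash G(\A)}\varphi(g)\,\E_E(\chi,f,s,g)\,dg=\Lf^S(s+\tfrac12,\pi,\chi,\st)\,d_S(s).
\]
Given $s_0$, the data can be chosen so that $d_S$ is holomorphic and non-zero at $s_0$.
\end{Thm}

\section{The Completed $\Lf$-function}

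From now on $\pi$ is cuspidal, so that $\Phi(\pi_v)=\one\oplus\st\circ\phi_v$. We state the main theorem and the two results on which it rests, and then deduce it from them. The parameter $\psi_\pi$ is defined in Theorem \ref{thm:lift}.

\begin{Thm}\label{thm:main}
Let $\tau$ be a unitary cuspidal representation of $GL_r(\A)$ and $\chi$ a unitary Hecke character.
\begin{enumerate}
\item $\Lf(s,\pi\times\tau)$ is meromorphic, and $\Lf(s,\pi\times\tau)=\varepsilon(s,\pi\times\tau)\Lf(1-s,\pi\times\tau^\vee)$.
\item If $s_0$ is a pole of $\Lf(s,\pi,\chi,\st)$, then $\psi_\pi$ has a summand $\eta[d]$ with $\eta=\chi^{-1}|\cdot|^{it}$, $t\in\R$ and $d\le3$, and
\[
s_0+it\in\left\{\tfrac{1-d}2,\ \tfrac{3-d}2,\ \dots,\ \tfrac{d+1}2\right\}.
\]
\item Away from these finitely many poles, $\Lf(s,\pi,\chi,\st)$ is bounded in vertical strips.
\end{enumerate}
\end{Thm}

\begin{Thm}[Lifting]\label{thm:lift}
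There is a unique orthogonal parameter $\psi=\psi_\pi$ with $\Phi_{\psi,v}=\Phi(\pi_v)$ for almost all $v$. It has the following properties.
\begin{enumerate}
\item $\Phi_{\psi,v}\le\Phi(\pi_v)$ for every $v$. If $\psi$ is generic, equality holds for every $v$.
\item The representation $\bigotimes_vJ(\Phi(\pi_v))$ of $GL_8(\A)$ is automorphic.
\item If $\psi$ is not generic, it has one of the following forms. Here $\omega$ is a Hecke character, and $\xi$ is a two-dimensional isobaric sum of unitary cuspidal representations.
\begin{itemize}
\item[(N1)] $\one\boxplus\omega\boxplus\xi[3]$, where $\Ad\xi=\xi\boxplus\omega$.
\item[(N2)] $\one\boxplus\one[3]\boxplus\xi[2]$, where $\xi$ has trivial central character.
\item[(N3)] $\one\boxplus\Ad\xi\boxplus\xi[2]$, where $\xi$ has trivial central character.
\end{itemize}
\end{enumerate}
\end{Thm}

\begin{Prop}[Holomorphy]\label{prop:strip}
Let $S$ be large. In the strip $\frac12\le\Real s<1$, the function $\Lf^S(s,\pi,\chi,\st)$ is holomorphic, except for at most a simple pole at $s=\frac12-it$ when $\chi^2=|\cdot|^{2it}$. If $\chi^2=\one$, it is also holomorphic at $s=3$ and $s=4$.
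\end{Prop}

Theorem \ref{thm:lift} is proved in Sections \ref{sec:local}--\ref{sec:shape}. Proposition \ref{prop:strip} is proved in Appendix \ref{app}, independently of those sections.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\psi=\psi_\pi$. For $\Real s\gg0$ we have
\begin{equation}\label{eq:quot}
\Lf(s,\pi\times\tau)=\frac{\Lf(s,\Pi_\psi\times\tau)}{\Lf(s,\tau)}\prod_vP_v(s),\qquad
P_v(s)=\frac{\Lf(s,\Phi(\pi_v)\otimes\phi_{\tau_v})}{\Lf(s,\Phi_{\psi,v}\otimes\phi_{\tau_v})},
\end{equation}
and $P_v=1$ for almost all $v$. By Theorem \ref{thm:lift}(1), (O1) and (O3), each $P_v$ is entire, and the two parameters occurring in it have the same $\gamma$-factor. Part (1) now follows from the functional equations of $\Lf(s,\Pi_\psi\times\tau)$ and $\Lf(s,\tau)$.

For (2), suppose first that $\psi=\one\boxplus\psi'$. The denominator in \eqref{eq:quot} cancels, so $\Lf(s,\pi,\chi,\st)$ is an entire multiple of $\Lf(s,\Pi_{\psi'}\times\chi)$. This is a product of shifted cuspidal $\Lf$-functions. Its poles are as described, with $d\le3$ by Theorem \ref{thm:lift}(3).

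Now suppose that $\one$ is not a summand of $\psi$. By Theorem \ref{thm:lift}, $\psi$ is generic and all $P_v=1$. In $\Real s\ge1$ the denominator $\Lf(s,\chi)$ has no zero, so any pole there comes from a summand $\chi^{-1}|\cdot|^{it}$ of $\psi$.

In $\frac12\le\Real s<1$ all local factors are holomorphic and non-zero, because the exponents of $\Phi_{\psi,v}$ lie in $(-\frac12,\frac12)$. By Proposition \ref{prop:strip}, after a shift of $s$ the only possible pole is a simple one at $s=\frac12$, with $\chi^2=\one$. But cuspidal representations of orthogonal type have root number $1$ \cite[Theorem 1.5.3]{Art}, and the other summands of $\psi\otimes\chi$ come in dual pairs. Hence $\Lf(s,\Pi_\psi\times\chi)$ and $\Lf(s,\chi)$ both vanish to even order at $\frac12$, and their quotient cannot have a simple pole. This proves (2) in $\Real s\ge\frac12$. The functional equation and the self-duality of $\psi$ give the other half-plane.

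By \eqref{eq:quot}, $\Lf(s,\pi,\chi,\st)$ is a quotient of entire functions of finite order. After we clear its finitely many poles with a polynomial, it is therefore entire of finite order. The function is bounded on vertical lines far to the right and, by (1), far to the left. The Phragm\'en--Lindel\"of principle gives (3).
\end{proof}

\section{Local Transfer}\label{sec:local}

Fix a place $v$. For $X\in\{G,PGL_3,SO_4,SL_3\}$ let $SD(X)\subset D(X)$ be the subspace of stable characters. Endoscopic transfer gives linear maps
\[
t_X:SD(X)\to D(G)\quad(X=PGL_3,SO_4),\qquad T_X:SD(X)\to D(\Ht)\quad(X=G,SO_4,SL_3).
\]
We use the Whittaker-normalized transfer factors, with $\Delta_{IV}$ omitted. All the data are split, so these factors equal $1$ on the split torus. They satisfy the global product formula.

To an $L$-parameter $\phi$ of $X$ we attach $\Theta_\phi\in D^{\rho\circ\phi}(X)$. If $\phi$ is discrete, $\Theta_\phi$ is the sum of the characters in its packet. For $X=G$ each member is weighted by the dimension of its representation of the component group. If $\phi$ is not discrete, it is the parameter of an essentially square-integrable representation $\delta$ of a proper Levi subgroup $M$, which is $GL_2$ or a torus. We then put $\Theta_\phi=\Ind_M^X\Theta_\delta$. For $X\neq G$ the $\Theta_\phi$ form a basis of $SD(X)$, as one sees by restriction from $GL_3$ or $GSO_4$.

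\begin{Thm}[Takanashi \cite{Tak} for finite $v$; Shelstad \cite{She} and Mezo \cite{Mez} for archimedean $v$]\label{thm:ecr}
\leavevmode
\begin{enumerate}
\item The $\Theta_\phi$ form a basis of $SD(G)$. For $X=PGL_3$ or $SO_4$ we have $t_X\Theta_\phi\in D^{\rho\circ\phi}(G)$.
\item For $X=G$ or $SO_4$ and $\phi$ discrete, we have $T_X\Theta_\phi\in D^{\rho\circ\phi}(\Ht)$. It is non-zero if $X=G$.
\end{enumerate}
\end{Thm}

We explain two points that are not literally in these references. First, for finite $v$, the identities of \cite{Tak} express each tempered irreducible character of $G$ through transfers of the $\Theta_\phi$. Hence $D(G)$ is spanned by the $\Theta_\phi$ of $G$ and by the $t_X\Theta_{\phi'}$ with $\phi'$ discrete. No non-zero combination of the latter is stable \cite{Art96}, and this gives the basis in (1). Second, for real $v$, the non-vanishing in (2) can be read off on a compact Cartan subgroup of $G(\R)\subset H(\R)$. There the transfer factor is $1$ and the norm of $t\theta$ is $t^3$.

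\begin{Lem}\label{lem:levi}
Let $X\in\{G,SO_4,SL_3\}$ and let $M$ be a proper Levi subgroup of $X$. Then $M$ is identified with a Levi subgroup of $G$, compatibly with $\rho$. For every essentially square-integrable $\delta$,
\[
T_X\bigl(\Ind_M^X\Theta_\delta\bigr)=T_G\bigl(\Ind_M^G\Theta_\delta\bigr),
\]
and this is a non-zero, properly induced element of $D^{\Phi(\delta)}(\Ht)$.
\end{Lem}

\begin{proof}
The space $\Ht$ has three classes of proper Levi subspaces $\bM\rtimes\theta$. Each has a single elliptic endoscopic group $M$, which is a Levi subgroup of $G$. The proper Levi subgroups of $X$ are among these \cite[\S3]{Gan2}. The transfer factors for $(\bM\rtimes\theta,M)$ inherited from $X$ and from $G$ are proportional, and both equal $1$ on the split torus, so they agree. Transfer commutes with induction, which gives the equality.

The datum $M$ is the principal one, so its transfer factor is identically $1$. Up to a positive constant, $\Theta_\delta$ therefore transfers to the twisted character of the following representation $\delta^H$ of $\bM(F_v)$.
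\begin{itemize}
\item If $\bM$ has semisimple rank $0$ or $1$, then $M=\bM/(1-\theta)Z(\bM)$ and $\delta^H$ is the pull-back of $\delta$.
\item Otherwise $\bM=GL_2^3/\{(z_1,z_2,z_3):z_1z_2z_3=1\}$, with $\theta$ permuting the factors, and $\delta^H=\delta\otimes\delta\otimes\delta$.
\end{itemize}
In both cases $\delta^H$ is generic and $\Phi(\delta^H)=\Phi(\delta)$. The representation $\Ind_\bM^H\delta^H$ has exactly one generic constituent, occurring once. That constituent is $\theta$-stable, and so it has a non-zero coefficient in the twisted character.
\end{proof}

Thus $T_X\Theta_\phi\in D^{\rho\circ\phi}(\Ht)$ for all $\phi$ when $X=G$ or $SO_4$. We have no such statement for the discrete parameters of $SL_3$, and the next proposition removes them. Define $b:SD(SL_3)\to SD(G)$ by
\[
b\,\Theta_\phi=0\quad(\phi\text{ discrete}),\qquad b\bigl(\Ind_M^{SL_3}\Theta_\delta\bigr)=\Ind_M^G\Theta_\delta .
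\]

\begin{Prop}\label{prop:r}
There is a linear map $r:D(\Ht)\to SD(G)$ such that $r(D^\Phi(\Ht))\subset D^\Phi(G)$ for all $\Phi$, and
\[
r\circ T_G=\mathrm{id},\qquad r\circ T_{SL_3}=b.
\]
\end{Prop}

\begin{proof}
The map $\phi\mapsto\rho\circ\phi$ is injective on the parameters of $G$ \cite{Gri,Lar}. For each such $\phi$, with $\Phi=\rho\circ\phi$, we construct a linear form $\ell_\phi$ on $D(\Ht)$ with three properties:
\begin{itemize}
\item it factors through the projection $x\mapsto x_\Phi$ onto $D^\Phi(\Ht)$;
\item $\ell_\phi(T_G\Theta_\phi)=1$;
\item $\ell_\phi(T_{SL_3}\Theta_{\phi'})=0$ for every discrete parameter $\phi'$ of $SL_3$.
\end{itemize}
By Lemma \ref{lem:levi}, the map $r(x)=\sum_\phi\ell_\phi(x)\Theta_\phi$ is then as required.

For archimedean $v$ the third condition is empty, and the first two can be met because $T_G\Theta_\phi\ne0$.

Let $v$ be finite. We recall the following from \cite[I.4.17 and XI]{MW}. The space $D(\Ht)$ is the direct sum of the span $D_{\rm ell}$ of the elliptic tempered characters and the span $D_{\rm ind}$ of the properly induced ones. The elliptic scalar product is positive definite on $D_{\rm ell}$ and vanishes on $D_{\rm ind}$. The characters of elliptic triplets form an orthogonal basis of $D_{\rm ell}$. The stable elliptic characters of the three endoscopic groups transfer, isometrically up to constants, onto mutually orthogonal subspaces with sum $D_{\rm ell}$.

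The character of a triplet involves only the constituents of one representation induced from a discrete series. Hence $D_{\rm ell}$ and $D_{\rm ind}$ are graded by the parameter, and the graded pieces of $D_{\rm ell}$ are mutually orthogonal.

If $\phi$ is not discrete, $T_G\Theta_\phi$ is a non-zero element of $D_{\rm ind}$, and we choose $\ell_\phi$ to vanish on $D_{\rm ell}$. If $\phi$ is discrete, put
\[
\ell_\phi(x)=\frac{\langle x_\Phi,T_G\Theta_\phi\rangle}{\langle T_G\Theta_\phi,T_G\Theta_\phi\rangle}.
\]
For $x=T_{SL_3}\Theta_{\phi'}$ with $\phi'$ discrete, the numerator equals $\langle x,T_G\Theta_\phi\rangle=0$.
\end{proof}

\section{Comparison of Trace Formulas}

This section proves the following weaker form of Theorem \ref{thm:lift}(1).

\begin{Thm}\label{thm:coarse}
There is an orthogonal parameter $\psi$ such that $\Phi_{\psi,v}=\Phi(\pi_v)$ for almost all $v$ and $\Phi_{\psi,v}\preceq\Phi(\pi_v)$ for all $v$.
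\end{Thm}

\subsection{Known Liftings}

\begin{Lem}\label{lem:known}
Let $\sigma$ be a unitary discrete automorphic representation of a group $Y$.
\begin{enumerate}
\item Let $Y$ be $H$ or a Levi subgroup of $H$. Then there is an orthogonal $\psi$ with $\Phi_{\psi,v}\preceq\Phi(\sigma_v)$ for all $v$, and with equality for almost all $v$.
\item Let $Y$ be $PGL_3$, $SO_4$, or a proper Levi subgroup of $G$, $PGL_3$, $SO_4$ or $SL_3$. Then there is an orthogonal $\psi$, having $\one$ as a summand, with $\Phi_{\psi,v}=\Phi(\sigma_v)$ for all $v$.
\item If $Y=SL_3$ and $\sigma$ is not cuspidal, then $\Phi_{\psi,v}=\Phi(\sigma_v)$ for all $v$, with $\psi=\one[5]\boxplus\one[3]$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Pull the forms in $\sigma$ back to the corresponding Levi subgroup of $SO_8$. They remain square-integrable modulo the center, and we choose an irreducible summand of the resulting space. It is a tensor product of Speh representations $\tau_i[d_i]$ and of a discrete representation $\sigma_0$ of some $SO_{2m}$. Let $\psi_0$ be Arthur's parameter of $\sigma_0$, and put $\psi=\psi_0\boxplus\bigl(\boxplus_i(\tau_i[d_i]\boxplus\tau_i^\vee[d_i])\bigr)$. By \cite[Theorem 1.5.2]{Art}, $\sigma_{0,v}$ lies in the packet of $\psi_{0,v}$.

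It remains to show that the members of this packet have parameters in $U=\{\Phi:\Phi_{\psi_0,v}\preceq\Phi\}$. The packet is defined by induction from one with bounded parameter, so by Lemma \ref{lem:tri} we may assume that $\psi_{0,v}$ is bounded. For $x$ in the component group, the sum
\[
\sum_{\sigma'}\langle s_{\psi_{0,v}}x,\sigma'\rangle\,\Theta_{\sigma'}
\]
over the packet is the transfer of a stable character on an endoscopic group \cite[Theorem 2.2.1]{Art}. That stable character is obtained, on each factor of the endoscopic group, by expanding the twisted character of a Langlands quotient of a general linear group in standard characters \cite[\S2.2]{Art}. By Lemma \ref{lem:tri} it involves only parameters in $U$. The tempered character identities then place the displayed sum in $D_U$. Fourier inversion in $x$ isolates the members with a given character of the component group. They occur with positive multiplicities, so each has its parameter in $U$.

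(2) For a torus this is clear. For $PGL_3$ take $\one\boxplus\one\boxplus\sigma\boxplus\sigma^\vee$. For the two Levi subgroups $GL_2$ take, respectively,
\[
\one\boxplus\one\boxplus\omega_\sigma\boxplus\omega_\sigma^{-1}\boxplus\sigma\boxplus\sigma^\vee
\qquad\text{and}\qquad
\one\boxplus\Ad\sigma\boxplus\sigma\boxplus\sigma^\vee .
\]
For $SO_4$, the representation $\sigma$ occurs in the restriction of a discrete representation $\sigma_1\otimes\sigma_2$ of $GSO_4$ \cite{HS,Xu1}. Take $\one\boxplus\Ad\sigma_2\boxplus(\sigma_1\boxtimes\sigma_2)$. The last term is Arthur's parameter of $\sigma$, so this sum is orthogonal. The liftings $\Ad$ and $\boxtimes$ are compatible with all places \cite{GJ,Ram}. A one-dimensional representation $\eta\circ\det$ of $GL_n$ is read as $\eta[n]$ throughout.

(3) The only non-cuspidal discrete representation of $SL_3$ is the trivial one.
\end{proof}

\begin{Lem}\label{lem:sep}
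Let $\sigma$ be a unitary cuspidal representation of $GL_3(\A)$, and suppose that $c_v(\psi)=\Ad c_v(\sigma)$ for almost all $v$. Then $\psi$ is generic and $\one$ is not a summand of $\psi$.
\end{Lem}

\begin{proof}
If $\psi$ is not generic, almost every $c_v(\psi)$ has an eigenvalue of absolute value at least $q_v^{1/2}$. By unitarity, the eigenvalues of $c_v(\sigma)$ are then $q_v^au,\ u',\ q_v^{-a}u$ with $|u|=|u'|=1$ and $a\ge\frac14$. So $|\tr c_v(\sigma)|\ge q_v^{1/4}-1$ for almost all $v$. This contradicts the convergence of $\sum_v|\tr c_v(\sigma)|^2q_v^{-s}$ for $s>1$ \cite{JS}.

If $\psi$ is generic and contains $\one$, then $\Lf^S(s,\Pi_\psi)$ has a pole at $s=1$. But this function equals $\Lf^S(s,\sigma\times\sigma^\vee)/\zeta_F^S(s)$, which is finite at $s=1$.
\end{proof}

\subsection{The Stabilized Formulas}
Let $S$ be a finite set of places containing the archimedean places and the places where $\pi$ ramifies. We take it large enough for the stabilization in \cite{MW}, and so that the ring of $S$-integers has class number one. Let $c=(c_v)_{v\notin S}$ be the images under $\rho$ of the Satake classes of $\pi$.

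For each group $X$, and for $\Ht$, let $I^X_c$ be the part of the discrete part of the trace formula made up of the representations whose Satake classes map to $c$. We also require their archimedean infinitesimal character to have the same image under $\rho$ as that of $\pi$. We regard $I_c^X$ as a distribution on $X(F_S)$. It is the trace on the corresponding part of the discrete spectrum, plus a combination of characters of constituents of representations induced from the discrete spectra of proper Levi subgroups. For $\Ht$ these are twisted characters, and the Levi subgroups are those of $H$.

Let $S^X_c$ be the stable analogue of $I^X_c$. The stabilization \cite{Art03}, \cite[X.8.1]{MW}, \cite{HD} gives
\begin{align}
I^G_c&=S^G_c+\iota_1\,t_{PGL_3}S^{PGL_3}_c+\iota_2\,t_{SO_4}S^{SO_4}_c,\label{eq:G}\\
I^{\Ht}_c&=\iota_3\,T_GS^G_c+\iota_4\,T_{SL_3}S^{SL_3}_c+\iota_5\,T_{SO_4}S^{SO_4}_c,\label{eq:H}
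\end{align}
with all $\iota_j>0$. The maps are the tensor products over $S$ of the local ones. In \eqref{eq:H} the test function is taken to be zero on the non-split members of the $K$-space.

These distributions may be infinite sums of characters, with finitely many terms non-zero on any given test function. The maps of Section \ref{sec:local} extend to such sums, because their matrices have finitely many non-zero entries in each row and column. For $T_{SL_3}$ on discrete parameters this follows from the isometry recalled in the proof of Proposition \ref{prop:r}. All the other maps are graded, with finite-dimensional pieces.

\begin{Lem}\label{lem:av}
We have $S^{PGL_3}_c=I^{PGL_3}_c$. For $X=SL_3$ or $SO_4$ we have $S^X_c=\Av I^X_c$, where $\Av$ averages over conjugation by $GL_3(F_S)$ or $GSO_4(F_S)$, respectively.
\end{Lem}

\begin{proof}
The group $PGL_3$ has no proper elliptic endoscopic group. In the other two cases the conjugation action on invariant distributions factors through a finite quotient of $F_S^\times$, by the determinant or the similitude character. It fixes the stable distribution $S^X_c$.

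The difference $I^X_c-S^X_c$ is a sum of transfers from proper elliptic endoscopic data unramified outside $S$. Each of these is attached to a non-trivial Hecke character $\eta$ unramified outside $S$, and conjugation acts on the transfer through $\eta|_{F_S^\times}$ \cite{HS,Xu1}. This restriction is non-trivial, since $\A^\times=F^\times F_S^\times\prod_{v\notin S}\mathcal O_v^\times$. So $\Av$ kills the difference.
\end{proof}

\subsection{Proof of Theorem \ref{thm:coarse}}
Suppose that an orthogonal $\psi$ satisfies $c_v(\psi)=c_v$ for almost all $v$. It is then unique, and we put $U_v=\{\Phi:\Phi_{\psi,v}\preceq\Phi\}$. If there is no such $\psi$, put $U_v=\emptyset$. Let $\D(X)$ be the space of sums of irreducible characters of $X(F_S)$ whose parameter at each $v\in S$ lies in $U_v$.

Let $R_c$ be the trace on the part of the discrete spectrum of $G$ determined by $c$. It contains the character of $\pi_S$ with positive multiplicity. It suffices to prove that $R_c\in\D(G)$. Indeed, this shows that $\psi$ exists and that $\Phi(\pi_v)\in U_v$ for $v\in S$, and $S$ may be chosen to contain any given place.

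By Lemmas \ref{lem:tri}, \ref{lem:known} and \ref{lem:av},
\begin{equation}\label{eq:in}
I^{\Ht}_c\in\D(\Ht),\qquad I^G_c-R_c\in\D(G),\qquad S^X_c\in\D(X)\quad(X=PGL_3,SO_4).
\end{equation}
By Lemma \ref{lem:tri} and Section \ref{sec:local}, the maps $t_X$, $T_{SO_4}$, $r$ and $b$ respect the spaces $\D$. Applying $r$ to \eqref{eq:H} therefore gives
\begin{equation}\label{eq:key}
\iota_3\,S^G_c+\iota_4\,b\,S^{SL_3}_c\in\D(G).
\end{equation}
There are two cases.

\emph{Case 1: there is no cuspidal $\sigma$ on $GL_3$ with $\Ad c_v(\sigma)=c_v$ for almost all $v$.} Every cuspidal representation of $SL_3$ occurs in the restriction of a cuspidal representation of $GL_3$ \cite{HS}. So $I^{SL_3}_c$ has no cuspidal term. By Lemmas \ref{lem:known} and \ref{lem:av}, $S^{SL_3}_c\in\D(SL_3)$. Then \eqref{eq:key} gives $S^G_c\in\D(G)$, and \eqref{eq:G} and \eqref{eq:in} give $R_c\in\D(G)$.

\emph{Case 2: there is such a $\sigma$.} By Lemma \ref{lem:sep}, none of the representations in Lemma \ref{lem:known}(2) and (3) has Satake classes mapping to $c$. Hence the Levi terms of $I^G_c$ and the last two terms of \eqref{eq:G} vanish, and $S^G_c=R_c$. For the same reason, $I^{SL_3}_c$ is a trace on cusp forms.

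The local components of a cuspidal representation of $GL_3$ are irreducible standard modules. By Lemma \ref{lem:av}, $S^{SL_3}_c$ is therefore a combination of products $\bigotimes_{v\in S}\Theta_{\phi'_v}$ with non-negative coefficients. Each $b\,\Theta_{\phi'_v}$ is zero or the character of an actual representation of $G(F_v)$. So both terms of \eqref{eq:key} are sums of irreducible characters with non-negative coefficients. Nothing can cancel between them, and $R_c\in\D(G)$. \qed

\section{Proof of the Lifting Theorem}\label{sec:shape}

Let $\psi$ be the parameter of Theorem \ref{thm:coarse}. It is unique by \cite{JS}. We prove the parts of Theorem \ref{thm:lift} in the order (3), (1), (2).

\subsection{The Non-generic Parameters}
Write $\psi=\boxplus_dA_d[d]$, where $A_d$ is a self-dual isobaric sum of unitary cuspidal representations, of dimension $n_d$. Since $\psi$ is orthogonal, $n_d$ is even for even $d$. If $n_2=2$, then $A_2$ has trivial central character.

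Suppose that $n_d\ne0$ for some $d\ge5$. Then $d\in\{5,7\}$ and $A_d$ is a character with $A_d^2=\one$. The function
\[
\Lf^S(s,\pi,A_d,\st)=\Lf^S(s,\Pi_\psi\times A_d)/\Lf^S(s,A_d)
\]
has a factor $\zeta_F^S(s-\frac{d-1}2)$. At $s=\frac{d+1}2$ all its other factors converge absolutely, so it has a pole there. This contradicts Proposition \ref{prop:strip}.

For the remaining cases let $v$ be an unramified place and $q=q_v$. Call $\log_q|a|$ the \emph{exponent} of an eigenvalue $a$. The eigenvalues of $c_v(\psi)$ have the form
\begin{equation}\label{eq:pattern}
1,\ 1,\ x^{\pm1},\ y^{\pm1},\ (xy)^{\pm1}.
\end{equation}
So if $a^{\pm1}$ and $a'^{\pm1}$ are two of the three pairs, the third is $(aa')^{\pm1}$ or $(a/a')^{\pm1}$. The exponents of each $A_d$ lie in $(-\frac12,\frac12)$. Hence no eigenvalue of $A_d[d]$ has exponent $0$ when $d$ is even, which excludes $n_4=2$ and $n_2=4$. For non-generic $\psi$, four values of $(n_3,n_2,n_1)$ remain.

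\emph{$(1,0,5)$.} One pair has exponents $\pm1$, and the other two have exponents of absolute value less than $\frac12$. This contradicts \eqref{eq:pattern}.

\emph{$(2,0,2)$.} Let $a_1,a_2$ be the eigenvalues of $A_3$. Then $(qa_1)^{\pm1}$ and $(qa_2)^{\pm1}$ are two of the pairs. The third has exponents in $(-\frac12,\frac12)$, so it is $(a_1/a_2)^{\pm1}$. By \cite{GJ,JS},
\[
A_3\boxplus A_1=\one\boxplus\Ad A_3 .
\]
So $\one$ is a summand of $A_1$ or of $A_3$. If $A_3=\one\boxplus\eta$, the identity gives $A_1=\one\boxplus\eta^{-1}$. Thus $\one$ is always a summand of $A_1$, and $\psi$ has the form (N1).

\emph{$(1,2,1)$.} The only eigenvalues of exponent $0$ are the values of the characters $A_3$ and $A_1$. By \eqref{eq:pattern} both characters are trivial, and $\psi$ has the form (N2).

\emph{$(0,2,4)$.} Let $a^{\pm1}$ be the eigenvalues of $A_2$. Two of the pairs are $(q^{1/2}a)^{\pm1}$ and $(q^{1/2}a^{-1})^{\pm1}$. The third consists of eigenvalues of $A_1$, so it is $a^{\pm2}$ and not $q^{\pm1}$. Hence $A_1=\one\boxplus\Ad A_2$, and $\psi$ has the form (N3).

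This proves (3).

\subsection{The Ramified Places}
Fix $v$, and put $\Phi_0=\Phi_{\psi,v}$ and $\Phi=\Phi(\pi_v)$. We know that $\Phi_0\preceq\Phi$.

If $v$ is archimedean, this says that $\Phi_0\le\Phi$. If moreover $\psi$ is generic, then $M(\Phi_0)$ is irreducible, and so $\Phi=\Phi_0$.

Let $v$ be finite, and suppose that $\Phi\ne\Phi_0$. Then $\lambda(\Phi)=\lambda(\Phi_0)$ and $e(\Phi)<e(\Phi_0)$. Among the parameters with a given $\lambda$, the one that is trivial on $SL_2$ is the least for $\le$. The one with $J$ generic is the greatest \cite{Zel}.

If $\psi$ were generic, we would have $\Phi\le\Phi_0$, hence $\Phi\preceq\Phi_0$, a contradiction. So $\psi$ is not generic. If $\Phi_0$ is trivial on $SL_2$, then $\Phi_0\le\Phi$. This covers (N1): there $\Ad\xi$ is not cuspidal, so $\xi$ is dihedral or a sum of characters \cite{GJ}. It also covers (N2) and (N3), unless $\xi_v$ has parameter $\eta S_2$ with $\eta^2=\one$.

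In this last situation $\Phi_0$ is, in the cases (N2) and (N3) respectively,
\begin{align*}
\Phi_2&=\eta S_2|\cdot|^{1/2}\oplus\eta S_2|\cdot|^{-1/2}\oplus|\cdot|\oplus\one\oplus|\cdot|^{-1}\oplus\one,& e(\Phi_2)&=3,\\
\Phi_3&=\eta S_2|\cdot|^{1/2}\oplus\eta S_2|\cdot|^{-1/2}\oplus S_3\oplus\one,& e(\Phi_3)&=1.
\end{align*}
Note that $\Phi_2\le\Phi_3$. For both,
\[
\lambda=(\one\oplus\eta)\otimes\bigl(|\cdot|\oplus\one\oplus\one\oplus|\cdot|^{-1}\bigr).
\]
If the restriction of $\Phi$ to $SL_2$ is $\bigoplus S_{k_i}$, then $e(\Phi)=4-\sum_i(k_i^3-k_i)/12$. Since $\Phi$ factors through $\widehat G$, the partition $(k_i)$ is one of
\[
1^8,\qquad 2^21^4,\qquad 3\,2^21,\qquad 3^21^2,\qquad 7\,1 .
\]
The last is incompatible with $\lambda$. The others give $e(\Phi)=4,3,1,0$, respectively. As $e(\Phi)<e(\Phi_0)$, two possibilities remain.

If $e(\Phi)=0$, then $J(\Phi)$ is tempered, hence generic, and $\Phi_0\le\Phi$.

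If $e(\Phi)=1$, then $\Phi_0=\Phi_2$, and $\Phi$ has irreducible summands of dimensions $3,2,2,1$. The last of these is $\one$, because $\Phi=\one\oplus\st\circ\phi_v$. The first is $S_3$ or $\eta S_3$. If it were $\eta S_3$ with $\eta\ne\one$, the remaining characters $\eta,|\cdot|,\one,|\cdot|^{-1}$ could not form two segments of length two. So it is $S_3$, which forces $\Phi=\Phi_3\ge\Phi_0$. This proves (1).

\subsection{Automorphy}
Consider the representation of $GL_8(\A)$ induced from the cuspidal data $\tau_i|\det|^j$ of $\psi$. Its component at $v$ has the same constituents as $M(\Phi_{\psi,v})$. By (1), $J(\Phi(\pi_v))$ is one of them, and for almost all $v$ it is the spherical one. Hence $\bigotimes_vJ(\Phi(\pi_v))$ is a constituent of the global induced representation. Every such constituent is automorphic \cite{Lan}. This proves (2). \qed

\section{Application: The Lift to $GL_7$}

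\begin{Thm}\label{thm:GL7}
For a cuspidal representation $\pi$ of $G(\A)$, the following conditions are equivalent.
\begin{enumerate}
\item The representation $\bigotimes_vJ(\st\circ\phi_v)$ of $GL_7(\A)$ is automorphic.
\item Some automorphic representation of $GL_7(\A)$ has parameter $\st\circ\phi_v$ at almost all $v$.
\item $\one$ is a summand of $\psi_\pi$.
\item Either $\psi_\pi$ is not generic, or $\Lf(s,\pi,\one,\st)$ does not vanish at $s=1$.
\end{enumerate}
When they hold, $\Lf(s,\pi\times\tau)$ has finitely many poles for every unitary cuspidal $\tau$ on every $GL_r$.
\end{Thm}

\begin{proof}
Put $\psi=\psi_\pi$. Clearly (1) implies (2). Assume (2). By \cite{Lan,JS} we have $\Pi_\psi=\one\boxplus\Pi'$ for some isobaric $\Pi'$. This gives (3) if $\psi$ is generic, and otherwise (3) holds by Theorem \ref{thm:lift}(3).

Assume (3), and write $\psi=\one\boxplus\psi'$. Theorem \ref{thm:lift}(1) and (O2) give $\Phi_{\psi',v}\le\st\circ\phi_v$ for all $v$. Then (1) follows from \cite{Lan}, as at the end of Section \ref{sec:shape}. Also, by \eqref{eq:quot}, $\Lf(s,\pi\times\tau)$ is an entire multiple of $\Lf(s,\Pi_{\psi'}\times\tau)$, which has finitely many poles.

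Finally, let $\psi$ be generic, and let $m$ be the multiplicity of $\one$ in $\psi$. By \eqref{eq:quot}, the order of vanishing of $\Lf(s,\pi,\one,\st)$ at $s=1$ is $1-m$. So (3) and (4) are equivalent.
\end{proof}

We expect these conditions to hold for every $\pi$. A counterexample would have Hecke eigenvalues resembling those of an adjoint lift from $GL_3$. Relations among the eigenvalues of Satake classes, such as \eqref{eq:pattern}, cannot rule this out.

Theorem \ref{thm:lift} also reaches two further $\Lf$-functions, whether or not the conditions hold.

\begin{Cor}
Let $V$ be the irreducible representation of $\widehat G$ of dimension $14$ or $27$. For every cuspidal $\pi$, the function $\Lf(s,\pi,V)=\prod_v\Lf(s,V\circ\phi_v)$ is meromorphic and satisfies
\[
\Lf(s,\pi,V)=\varepsilon(s,\pi,V)\,\Lf(1-s,\pi,V).
\]
\end{Cor}

\begin{proof}
We have
\[
\textstyle\bigwedge^2(\one\oplus\st)=V_{14}\oplus\st\oplus\st,\qquad \Sym^2(\one\oplus\st)=V_{27}\oplus\st\oplus\one\oplus\one .
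\]
The exterior and symmetric square $\Lf$-functions of $\Pi_\psi$, formed with the factors of the local parameters, are meromorphic and satisfy the functional equation \cite{Sha,CST}. By (O1) and (O3), replacing $\Phi_{\psi,v}$ by $\Phi(\pi_v)$ does not change their $\gamma$-factors. Now divide by the appropriate powers of $\Lf(s,\pi,\one,\st)$ and of the completed zeta function of $F$.
\end{proof}

\appendix

\section{Holomorphy of the Eisenstein Series}\label{app}

We prove Proposition \ref{prop:strip}. By Theorem \ref{thm:segal}, the variable $s$ of the Eisenstein series corresponds to $s+\frac12$ in the $\Lf$-function. In $\Real s\ge0$ the factor $j_E(\chi,s)$ is holomorphic, apart from the simple pole of $\Lf(2s+1,\chi^2)$ at $s=-it$ when $\chi^2=|\cdot|^{2it}$.

The series $\E_E$ is holomorphic on the unitary axis \cite[VI.2.1]{MW95}, and it converges for $\Real s>\frac52$. At $s=\frac52$ it has at most a simple pole. The residue there is constant, hence orthogonal to $\pi$. It remains to show that $\E_E$ is holomorphic for $0<\Real s<\frac12$. We give the argument for an arbitrary unitary $\chi$; compare \cite{Seg2}.

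The series is concentrated on the Borel subgroup, so it suffices to treat its constant term along that subgroup. This constant term is a sum of intertwining operators $M(w,s)$, over the shortest representatives $w$ of the cosets of the Weyl group of the Levi subgroup.

Let $\beta$ be the central simple root of $D_4$. Say that a root has \emph{level} $k$, for $0\le k\le3$, if it is the sum of $\beta$ and $k$ distinct outer simple roots. The roots of the Heisenberg radical are the eight roots having a level, together with the highest root. On a coroot of level $k$ the inducing character is $\chi|\cdot|^{s+3/2-k}$. On the highest coroot it is $\chi^2|\cdot|^{2s}$.

At a place $v\in S$, the operator $M_v(w,s)$ is a product of rank-one operators for $SL_2$ over finite extensions of $F_v$. Such an operator, with parameter $z$, is holomorphic unless $\Real z\in-\frac12\Z_{\ge0}$. For $0<\Real s<\frac12$ this does not happen for $z=s+\frac32-k$ or for $z=2s$.

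Now consider the places outside $S$. Let $B_k$ be the permutation representation of $\mathrm{Gal}(\overline F/F)$ on the roots of level $k$ inverted by $w$. The Gindikin--Karpelevich formula gives the factor
\[
\left(\frac{\Lf^S(2s,\chi^2)}{\Lf^S(2s+1,\chi^2)}\right)^{\epsilon}\ \prod_{k=0}^3\frac{\Lf^S(s+\frac32-k,\chi\otimes B_k)}{\Lf^S(s+\frac52-k,\chi\otimes B_k)},\qquad\epsilon\in\{0,1\}.
\]
The denominators converge absolutely, except those with $k=2$ and $k=3$.

If a root is inverted by $w$, then so is every root of the radical obtained from it by subtracting an outer simple root. Hence one inverted root of level $2$ forces at least two of level $1$, and two inverted roots of level $2$ force all three of level $1$. The root of level $3$ forces all three of level $2$. It follows that $B_3\subset B_2\subset B_1$ as Galois representations. So the two remaining denominators cancel against numerators, and we are left with
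\[
\Lf^S\bigl(s+\tfrac12,\chi\otimes B_1/B_2\bigr)\ \Lf^S\bigl(s-\tfrac12,\chi\otimes B_2/B_3\bigr)\ \Lf^S\bigl(s-\tfrac32,\chi\otimes B_3\bigr)\ \Lf^S(2s,\chi^2)^\epsilon,
\]
times absolutely convergent factors.

The Galois representations here factor through $S_3$, so they are sums of monomial representations. The displayed functions are therefore products of partial Hecke $\Lf$-functions of unitary characters. Such a function has poles only where its argument has real part $1$. For $0<\Real s<\frac12$, all four arguments have real part less than $1$. This proves the proposition. \qed

\end{document}
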